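\documentclass[a4paper,10pt]{scrartcl}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\LL{\mathbb{L}}
\newcommand\TT{\mathbb{T}}
\newcommand\EE{\mathbb{E}}
\newcommand\bfT{\mathbf{T}}
\newcommand\DR{\mathbf{DR}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\Aone{\mathbb{A}^1}
\newcommand\PP{\mathbb{P}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\cO{\mathcal{O}}
\newcommand\cN{\mathcal{N}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cl{\mathrm{cl}}
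\newcommand\vir{\mathrm{vir}}
\newcommand\Tot{\mathrm{Tot}}
\newcommand\Spec{\mathrm{Spec}}
\newcommand\half{[\tfrac12]}

\title{Away from $2$, $(-2)$-shifted symplectic schemes deform to shifted cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent\textbf{Abstract.} Let $X$ be an oriented projective $(-2)$-shifted symplectic derived scheme over $\CC$.
We show that a chain of algebraic families connects $X$ to such a scheme with smooth truncation, and connects $2^k$ copies of $X$, for some $k$, to the shifted cotangent bundle of a smooth projective scheme.
Once $2$ is inverted, the deformation classes form Thom's oriented cobordism ring, so that virtual Pontryagin numbers are complete invariants. \\
~\\
\noindent\textbf{R\'esum\'e.} Soit $X$ un sch\'ema d\'eriv\'e symplectique $(-2)$-d\'ecal\'e, projectif et orient\'e, sur $\CC$.
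Une cha\^ine de familles alg\'ebriques relie $X$ \`a un tel sch\'ema de tronqu\'e lisse, et relie $2^k$ copies de $X$, pour un certain $k$, au cotangent d\'ecal\'e d'un sch\'ema projectif lisse.
Apr\`es inversion de $2$, les classes de d\'eformation forment l'anneau de cobordisme orient\'e de Thom, et les nombres de Pontryagin virtuels sont des invariants complets.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Moduli spaces of sheaves on Calabi--Yau fourfolds are $(-2)$-shifted symplectic \cite{PTVV}. Donaldson--Thomas theory in dimension four rests on this fact, because an oriented projective $(-2)$-shifted symplectic derived scheme $X$ has
\begin{itemize}
\item a class in the oriented cobordism ring $\Omega^{SO}_*$, defined by Borisov--Joyce with $C^\infty$ methods \cite{BJ};
\item an algebraic virtual cycle $[X]^{\vir}$ with $\ZZ\half$-coefficients, defined by Oh--Thomas \cite{OT}.
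\end{itemize}
The simplest examples are the shifted cotangent bundles $\bfT^*[-2]M$ of smooth projective schemes. Their relative versions are the shifted conormal bundles studied by Calaque \cite{Cal}. For these the virtual cycle is just $[M]$. How far is a general $X$ from these examples, and does it have any further deformation invariants?

For smooth manifolds the corresponding questions are settled by transversality and by Thom's theorem: a compact derived manifold is cobordant to a manifold \cite{Spi}, and characteristic numbers detect cobordism. In algebraic geometry one cannot perturb equations, and the shifted Darboux theorem \cite{BBJ} is only local. We nevertheless obtain the same answer, using only projective families over the affine line.
\begin{itemize}
\item Every $X$ is deformation equivalent to one with smooth truncation, and $2^k$ copies of $X$ are deformation equivalent to some $\bfT^*[-2]M$ (Theorem \ref{thm-main}). In virtual dimension zero they are thus deformation equivalent to a finite set of oriented reduced points. There is a relative version for Lagrangians in $\bfT^*[-1]Y$ and conormal bundles.
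\item After inverting $2$, the ring of deformation classes is $\Omega^{SO}_*\half$ (Theorem \ref{thm-thom}). So $X$ and $X'$ have the same virtual Pontryagin numbers if and only if $2^kX$ and $2^kX'$ are deformation equivalent for some $k$. There is a version with insertions as well.
\end{itemize}

The closest earlier results are the following. Lowrey--Sch\"urg \cite{LS} (see also Annala \cite{Ann}) identify the cobordism of quasi-smooth derived schemes with the algebraic cobordism of Levine--Morel \cite{LM}; they impose formal group law relations on top of deformation equivalence. Park \cite{Park} characterizes the virtual cycle of $(-2)$-shifted symplectic fibrations by its functorial properties. That is a statement about one invariant, whereas we classify the spaces themselves.

Our proof starts from the derived deformation to the normal cone. Its compatibility with shifted symplectic structures was conjectured in \cite{Cal} and proved by Calaque--Safronov \cite{CS}; the related conjecture of \cite{Cal} on Poisson structures is a theorem of Tomi\'c \cite{Tom}. We take from \cite{Park} the symplectic push-forward, the symplectic zero loci, and the idea of viewing $X\times\Aone$ as a symplectic fibration over the deformation space. The isotropic cone comes from \cite{OT}, the idea of blowing it up from Kiem--Park \cite{KP}, and the splitting of orthogonal bundles at the cost of a power of $2$ from Edidin--Graham \cite{EG}. Our main step is to resolve the deformation space and push forward along the resolution, which produces an actual projective symplectic family. An explicit family that cancels a point then takes the special fiber apart.

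We do not determine the $2$-primary part, and we do not treat the shift $-1$. Both points are discussed at the end of the paper.

\subsection*{Basic notation and conventions}

\begin{itemize}
\item We work over $\CC$. A \textit{stack} is a quasi-compact and quasi-separated derived Artin stack, almost of finite presentation. \textit{Classical} means underived, and $X^{\cl}$ is the truncation of $X$. Fiber products, and zero loci $Z(s)$, are derived. Smooth schemes need not be connected.
\item A morphism is \textit{finitely presented} if its cotangent complex is perfect, and \textit{quasi-smooth} if this complex moreover has Tor-amplitude in degrees $\geq-1$. It is \textit{projective}, or a \textit{closed immersion}, if its truncation is.
\item $\Tot(\EE)$ is the stack of sections of a perfect complex $\EE$, and $\PP(V)$ is the bundle of lines in $V$. For a vector bundle $V$ on $W$, we write $W^V$ for the zero locus of the zero section of $V$.
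\item $\DR(Z/T)$ is the Hodge-completed de Rham complex, with Hodge filtration $F^\bullet$, internal differential $\delta$ and de Rham differential $d$. We have $\delta d=-d\delta$.
\item $Y$ is a smooth quasi-projective scheme and $S$ is a classical quasi-projective $Y$-scheme. The main case is $S=Y=pt$.
\end{itemize}

\section{Basics of symplectic fibrations}

\subsection{Exact forms}

Let $Z\to T$ be finitely presented. A relative closed $2$-form of degree $-2$ is a $0$-cocycle $\omega$ in $F^2\DR(Z/T)$.

\begin{definition}
\textbf{a)}~An \emph{exact structure} on $\omega$ is a null-homotopy of its image in $\DR(Z/T)$. \\
\textbf{b)}~If $\omega$ is non-degenerate, an \emph{orientation} is a trivialization of $\det\TT_{Z/T}$ whose square is the trivialization given by $\omega$. We use the sign conventions of \cite{OT,Park}. \\
\textbf{c)}~In this paper, a \emph{symplectic fibration} over $T$ is a finitely presented $Z\to T$ with a non-degenerate relative closed $2$-form of degree $-2$, an exact structure and an orientation. We write $\overline Z$ for $Z$ with the opposite orientation.
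\end{definition}

By the fiber sequence $F^2\to\DR\to\DR/F^2$, a form with an exact structure is the same thing as a pair $(f,\lambda)$, where $f$ is a function of degree $-1$ and $\lambda$ is a null-homotopy of $df$ in $\LL_{Z/T}[-1]$. In a strict model this reads $\delta f=0$, $\delta\lambda=df$ and $\omega=d\lambda$.

\begin{lemma}\label{lem-classical}
Assume that $T$ is classical. Then $\DR(Z/T)$ has no cohomology in negative degrees, and a function on $T$ which is locally a non-zero-divisor acts injectively on $H^0\DR(Z/T)$. If $Z\to T$ is a closed immersion into a scheme, then $H^0\DR(Z/T)$ is the ring of functions on the formal completion of $T$ along $Z$.
\end{lemma}
\begin{proof}
The assertions pass to limits, so by smooth descent we may assume that $Z$ and $T$ are affine. Choose a closed immersion $Z\to\mathbb A^m_T$. Then $\DR(Z/T)$ is the completion of $\Omega^\bullet_{\mathbb A^m_T/T}$ along $Z^{\cl}$ (see \cite[\S4]{Bha}, and \cite[\S2]{CPTVV} for the independence of the derived structure). This complex sits in non-negative degrees and its terms are flat over $T$. For the last assertion take $m=0$.
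\end{proof}

Hence, \emph{over a classical base, an exact structure is unique if it exists}. Over $T=pt$ it always exists. Indeed $H^0\DR(Z)$ consists of locally constant functions, and $\omega$ restricts to zero on points.

\subsection{Push-forwards and Darboux models}

Let $Z$ be a symplectic fibration over $T$, and let $p:T\to T'$ be finitely presented. In view of the fiber sequence $\LL_{T/T'}|_Z\to\LL_{Z/T'}\to\LL_{Z/T}$, the null-homotopy $\lambda$ lifts $df\in\LL_{Z/T'}[-1]$ to a section of $\LL_{T/T'}|_Z[-1]$. This section is the \textit{moment map}
$$
\mu:Z\longrightarrow\bfT^*[-1](T/T')\,.
$$
Let $p_*Z$ be its zero locus. On $p_*Z$ we have a null-homotopy of $df$ relative to $T'$, hence an exact form.

\begin{proposition}[Park \cite{Park}]\label{prop-push}
$p_*Z$ is a symplectic fibration over $T'$. Its formation commutes with base change on $T'$ and with composition of morphisms, and $p_*(Z\times_{T'}Z')\cong p_*Z\times_{T'}Z'$ for every symplectic fibration $Z'$ over $T'$.
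\end{proposition}

Let us recall why. The map $\mu$ pulls the tautological $1$-form back to $df$, so it is isotropic. It is Lagrangian because the form on $Z/T$ is non-degenerate, as in the proof of \cite[Lemma 2.13]{Cal}. So $p_*Z$ is a Lagrangian intersection. Its tangent complex has a filtration with pieces $\LL_{T/T'}[-2]$, $\TT_{Z/T}$ and $\TT_{T/T'}$, which gives the orientation.

\begin{remark}\label{rem-closed}
If $p$ is quasi-smooth then $\bfT^*[-1](T/T')$ is affine over $T$, so $p_*Z\to Z$ is a closed immersion.
\end{remark}

\begin{example}\label{ex-conormal}
For $Z=T$ we get $p_*T=\bfT^*[-2](T/T')$ with its canonical form. A symplectic fibration over $Y$ is a Lagrangian in $\bfT^*[-1]Y$ by its moment map, and from this point of view $\bfT^*[-2](M/Y)$ is the shifted conormal bundle $\bfT^*_M[-1]Y$ of \cite{Cal}.
\end{example}

Let $E$ be an oriented orthogonal bundle on a classical stack $W$, and let $\tau$ be a section with $\tau\cdot\tau=0$. Its zero locus is $\Spec\,\cO_W[\xi]$, where $\xi$ is an $E$-valued coordinate of degree $-1$ and $\delta\xi=\tau$. The pair
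\begin{equation}\label{eq-darboux}
f=\tau\cdot\xi\,,\qquad\lambda=\xi\cdot d\xi
\end{equation}
makes it a symplectic fibration $Z(E,\tau)$ over $W$. For $\tau=0$ it is pulled back from the classifying stack of oriented orthogonal bundles, so $Z(E,0)$ is also defined when $W$ is derived.

\begin{definition}
For $W$ quasi-smooth over $Y$, the \emph{Darboux model} $\langle W,E,\tau\rangle$ is the push-forward of $Z(E,\tau)$ to $Y$. We abbreviate $\langle W,E,0\rangle$ to $\langle W,E\rangle$.
\end{definition}

If $P$ is a smooth scheme then $\langle P,E\rangle$ has truncation $P$.

\begin{lemma}\label{lem-hyperbolic}
For a vector bundle $V$ on $W$ we have $\langle W^V,E\rangle\cong\langle W,E\oplus V\oplus V^\vee\rangle$. For a line bundle $L$, the fibrations $\bfT^*[-2](W^L/Y)$ and $\bfT^*[-2](W^{L^{-1}}/Y)$ differ by a reversal of orientation.
\end{lemma}
\begin{proof}
By Proposition \ref{prop-push} it is enough to identify $\bfT^*[-2](W^V/W)$ with $Z(V\oplus V^\vee,0)$, and we may do so on $W=BGL_r$. Both are $\Spec\,\cO_W[\xi,\xi^\vee]$ with $\delta=0$ and, after normalizing the pairing, with the form $d\xi^\vee\cdot d\xi$. The exact structures agree by Lemma \ref{lem-classical}. When $r=1$, exchanging the two isotropic summands reverses the orientation.
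\end{proof}

\subsection{Deformation classes}

\begin{definition}
\textbf{a)}~Consider derived schemes $X$ that are symplectic fibrations over $Y$, together with a projective $Y$-morphism $X^{\cl}\to S$. A \emph{deformation} is such an object for $S\times\Aone\to Y\times\Aone$. \emph{Deformation equivalence} is the equivalence relation generated by identifying the fibers at $0$ and $1$ of a deformation. We write $\cN(S/Y)$ for the set of classes, and $\cN(S)$ if $Y=pt$. \\
\textbf{b)}~For a stack $T$, consider quasi-smooth stacks $Z$ with a projective morphism $Z\to T$. We write $\cQ(T)$ for the set of their classes, a deformation being such an object over $T\times\Aone$.
\end{definition}

Both sets are monoids under disjoint union, graded by the virtual dimension (the rank of $\TT_{X/Y}$, resp.~of $\TT_Z$). We impose no further relation and we do not group-complete. Products make them modules over $\cN(pt)$ and $\cQ(pt)$ respectively. The monoid $\cQ$ has projective push-forwards, smooth pull-backs, and operators $e(V):[Z]\mapsto[Z^V]$.

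Let $W$ be a classical scheme, projective over $S$, with an oriented orthogonal bundle $E$. Since $Y$ is smooth, a quasi-smooth scheme mapping to $W\times\Aone$ is quasi-smooth over $Y\times\Aone$. So Proposition \ref{prop-push} and Remark \ref{rem-closed} give an additive map
$$
\Theta_E:\cQ(W)\longrightarrow\cN(S/Y)\,,\qquad[Z]\longmapsto\langle Z,E\rangle\,.
$$
For $W=S$ and $E=0$ we call it $\Theta$; thus $\Theta[Z]=\bfT^*[-2](Z/Y)$. All these maps are $\cQ(pt)$-linear, where $[Z]\in\cQ(pt)$ acts on the target through $\bfT^*[-2]Z$.

\section{Deformations of quasi-smooth stacks}\label{sec-qs}

This Section collects the relations in $\cQ$ that we need. In derived algebraic cobordism \cite{LS,Ann} relations of this kind are part of the definition. We have to realize them by actual families.

\subsection{A point can be cancelled}

Let $N:=(\PP^1)^{\cO(-1)}$.

\begin{lemma}\label{lem-cancel}
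Let $T$ be a stack with a line bundle $L$, sections $t$ of $L$ and $t'$ of $L^{-1}$, and a null-homotopy of $tt'$. There is a projective quasi-smooth morphism $I\to T$, compatible with base change, which is the product with $pt\sqcup N$ over $\{t\neq0\}$ and is empty over $\{t'\neq0\}$.
\end{lemma}

\begin{corollary}\label{cor-group}
$\cQ(T)$ and $\cN(S/Y)$ are groups, with $-[Z]=[Z\times N]$ and $-[X]=[\overline X]$.
\end{corollary}
\begin{proof}[Proof of the Corollary]
Apply the Lemma to the cross $\{tt'=0\}\subset\mathbb A^2$. Its two axes give two deformations with a common fiber, so $[pt\sqcup N]=0$. A non-zero section of $\cO(1)$ deforms $(\PP^1)^{\cO(1)}$ to a point. By Lemma \ref{lem-hyperbolic} we get $\Theta[N]=[\overline{pt}]$, and so $[pt\sqcup\overline{pt}]=0$. Now take products.
\end{proof}

\begin{proof}[Proof of the Lemma]
It suffices to construct a $\Gm$-equivariant family over the cross, where $t$ and $t'$ have weights $1$ and $-1$. Let $\Sigma$ be the blow-up of $\mathbb A^2$ at the origin. It has homogeneous coordinates $x,y\in\cO(1)$ and $z\in\cO(-1)$, and the coordinates of $\mathbb A^2$ are $u=xz$ and $v=yz$. Give $x,y,z$ the weights $-1,1,0$. On the product of $\Sigma$ with the cross, consider the rank two bundle
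$$
V:=\ker\big(\cO(-1)\oplus\cO(-1)\oplus\cO\longrightarrow\cO\big)\,,\qquad(\alpha,\beta,\gamma)\longmapsto y\alpha-x\beta-t\gamma\,,
$$
and the triple
$$
\sigma:=\big(zu\,,\ z(v-t)\,,\ u+t'\big)\,.
$$
The image of $\sigma$ is $vu-u(v-t)-t(u+t')=-tt'=0$, so $\sigma$ is a section of $V$. All formulas are homogeneous, so $I:=Z(\sigma)$ is equivariant.

On $I^{\cl}$ we have $u^2=0$, $v(v-t)=0$ and $u=-t'$. So $I$ is projective over the cross, and empty where $t'\neq0$. At $(t,t')=(1,0)$ the components $(\alpha,\beta)$ identify $V$ with $\cO(-1)^{\oplus2}$, and $\sigma$ with $z\cdot(u,v-1)$. This section vanishes transversally at $(u,v)=(0,1)$. Its other zeroes form the exceptional curve, near which a change of basis turns $\sigma$ into $(0,z)$. So this fiber is $pt\sqcup N$. Finally, $\Gm$ acts simply transitively on $\{t\neq0\}$.
\end{proof}

\subsection{Divisors can be taken apart}

Let $W$ be a quasi-smooth stack, and let $a,b$ be sections of line bundles $L_1,L_2$. On $\PP(L_2\oplus\cO)$ we have homogeneous coordinates $x_1\in L_2(1)$ and $x_0\in\cO(1)$. Let $P$ be the restriction of this projective bundle to $Z(b)$, and write $Z_P$ for zero loci in $P$.

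\begin{lemma}\label{lem-add}
In $\cQ\big(Z(ab)\big)$ we have $\ [Z(ab)]-[Z(a)]=[Z_P(ax_1)]-[Z_P(a)]$.
\end{lemma}

We will use two facts about the algebraic cobordism $\Omega_*(S)$, which is generated by smooth schemes projective over $S$.
\begin{itemize}
\item It is presented by the \textit{double point relations} \cite{LP}. Let $W$ be smooth and projective over $S\times\PP^1$, with a smooth fiber $W_\zeta$ and with $W_0=A_1+A_2$ a sum of two transverse smooth divisors. Then $[W_\zeta]=[A_1]+[A_2]-[\PP(\cO(A_2)\oplus\cO)|_{A_1\cap A_2}]$.
\item The \textit{degree formula} \cite[Theorem 4.4.7]{LM}. If $M$ is smooth and connected, a class in $\Omega_{\dim M}(M)$ of degree $r$ over the generic point equals $r[M]+\sum c_i[M_i]$, with $c_i\in\Omega_*(pt)$ and $\dim M_i<\dim M$.
\end{itemize}

\begin{corollary}\label{cor-add}
\textbf{a)}~The rule $[M]\mapsto[M]$ defines a homomorphism $\Omega_*(S)\to\cQ(S)$. \\
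\textbf{b)}~Its image is stable under $e(L)$, for every line bundle $L$ on $S$. \\
\textbf{c)}~Let $A=\sum m_iA_i$ be an effective divisor in a smooth stack, with all $A_i$ smooth. Then in $\cQ(A)$ we have $[A]=\sum\pm[P_j^{L_j}]$, where $P_j$ is smooth and projective over $A$ and $L_j$ is a line bundle on $P_j$.
\end{corollary}
\begin{proof}[Proof of the Corollary]
\textbf{a)}~In a double point relation, $W_\zeta$ deforms to $W_0$. Apply the Lemma to the equations $a,b$ of $A_1,A_2$. The term $Z_P(a)$ is the projective bundle of the relation. As $L_1L_2$ is trivial on $A_2$, we may view $ax_1$ as a section of $\cO(1)$ and move it linearly to $x_0$. The zero locus of $x_0$ is a copy of $A_2$.

\textbf{b)}~Let $L$ be a line bundle on a smooth connected quasi-projective $M$. We show by induction on $\dim M$ that $e(L)[M]$ comes from $\Omega_*(M)$. Choose $L_1$ such that $L_1$ and $L_1L$ are globally generated. Apply the Lemma to a general section $a$ of $L_1$ and to the section $b=0$ of $L_2=L$. The bundle $L_1L(1)$ on $\PP(L\oplus\cO)$ is globally generated, so we may move $ab$ and $ax_1$ to general sections. By Bertini we get
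$$
[H]-[A]=e(L)\big([M']-[\PP(L\oplus\cO)|_A]\big)\,,
$$
where $H$ and $A$ are smooth divisors in $M$, and $M'$ is smooth of degree one over $M$. By \textbf{a)} and the degree formula, the right-hand side is $e(L)[M]+\sum c_i\,e(L)[M_i]$ with $\dim M_i<\dim M$. The induction hypothesis applies to the $M_i$.

\textbf{c)}~Write an equation of $A$ as $ab$, where $b$ is an equation of some $A_i$. Then $P$ is smooth, and scaling the sections $ax_1$ and $a$ to zero brings $Z_P(ax_1)$ and $Z_P(a)$ to the required form. Conclude by induction on $\sum m_i$.
\end{proof}

\begin{proof}[Proof of the Lemma]
The idea is to cancel $Z(ab)$ against $Z(a)\times N$ away from $Z(b)$.

Let $e$ be the fiber coordinate of $\Tot(\cO(-1))$ over $\PP(L_2\oplus\cO)$, and let $\mathcal W$ be the zero locus of $ex_1-b$ in this total space. It is quasi-smooth, and the function $\varepsilon:=ex_0$ makes it projective over $W\times\Aone$. Its fiber at $\varepsilon=1$ is $W$. Let $T$ be the pull-back of $\mathcal W$ to the cross $\{\varepsilon\kappa=0\}\subset\mathbb A^2$. On $T$ the sections
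$$
t:=x_0\in\cO(1)\,,\qquad t':=\kappa e\in\cO(-1)
$$
have product $\varepsilon\kappa=0$, so Lemma \ref{lem-cancel} gives $I\to T$.

Over $\{x_0\neq0\}$ we have $I=I^+\sqcup I^-$, where the two parts correspond to $pt$ and $N$. The closed set $\{x_1=0\}$ lies in $\{x_0\neq0\}$. So we have two open substacks
$$
I_1:=I\setminus\big(I^-\cap\{x_1=0\}\big)\,,\qquad I_2:=I\setminus\big(I^+\cap\{x_1=0\}\big)\,,
$$
which cover $I$ and meet in $\{x_1\neq0\}$. Take the zero locus of $ax_1$ in $I_1$ and the zero locus of $a$ in $I_2$. Multiplication by $x_1$ identifies them over $I_1\cap I_2$, and we glue them to a stack $J=J(W,a,b)$ with a closed immersion $J\to I$. The maps $Z(a)\to Z(ax_1)\to Z(ax_1e)=Z(ab)$ give a morphism $J\to Z(ab)$.

Over each axis of the cross, $J$ is quasi-smooth and projective over $Z(ab)\times\Aone$. Its fiber at $(\varepsilon,\kappa)=(1,0)$ is $Z(ab)\sqcup(Z(a)\times N)$. Let $K(W,a,b)$ be its fiber at $(0,1)$. We have shown that
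\begin{equation}\label{eq-K}
[Z(ab)]-[Z(a)]=[K(W,a,b)]\,.
\end{equation}
At $\kappa=1$ the stack $I$ is empty where $e\neq0$. So $K(W,a,b)$ lies set-theoretically over $Z(b)$, and it does not change if $W$ is replaced with an open neighborhood of $Z(b)$.

Now let $b'$ be the fiber coordinate of $\Tot(L_2)$, let $\rho$ be a coordinate on $\Aone$, and let $W'\subset\Tot(L_2)\times\Aone$ be the zero locus of $\rho b'-b$. The stack $K(W',a,b')$ is quasi-smooth and maps to $Z(ab')$, hence to $Z(ab)\times\Aone$. The composite is projective, because $K(W',a,b')$ is projective over $W'$ and lies set-theoretically over $Z(b')=Z(b)\times\Aone$. So it is a deformation. Its fiber at $\rho=1$ is $K(W,a,b)$. The fiber of $W'$ at $\rho=0$ is the open neighborhood $\{x_0\neq0\}$ of $Z_P(x_1)$ in $P$, with $b'=x_1/x_0$. Hence $[K(W,a,b)]=[K(P,a,x_1)]$. We conclude by applying \eqref{eq-K} to $(P,a,x_1)$.
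\end{proof}

\section{Deforming to a shifted cotangent bundle}\label{sec-main}

\begin{theorem}\label{thm-main}
Let $X$ be a derived scheme which is a symplectic fibration over $Y$, with a projective $Y$-morphism $X^{\cl}\to S$.
\begin{enumerate}
\item $X$ is deformation equivalent to a finite disjoint union of Darboux models $\langle P,E\rangle$, with $P$ smooth and projective over $S$.
\item For some $k\geq0$, the disjoint union of $2^k$ copies of $X$ is deformation equivalent to $\bfT^*[-2](M/Y)$, with $M$ smooth and projective over $S$, and with a choice of orientation on each component.
\end{enumerate}
\end{theorem}

By Example \ref{ex-conormal}, the second part says that a multiple of the Lagrangian $X\to\bfT^*[-1]Y$ can be deformed to a shifted conormal bundle.

\subsection{A degeneration to a global Darboux model}

\subsubsection{The form extends over the deformation space}

Let $t$ be the coordinate on $\Aone$. The deformation space $D$ of $X\to Y$ (see \cite{CS}) is the stack over $Y\times\Aone$ defined by
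$$
D(T):=\mathrm{Map}_Y\big(T\times_{\Aone}\{0\},X\big)\,.
$$
It is an Artin $1$-stack. Indeed, for $X=\mathbb A^m_Y$ it is the quotient of $\mathbb A^m_Y\times\Aone$ by $\mathbb G_a^m$, where $g$ acts as the translation by $tg$. Attaching a cell of negative degree to the algebra of $X$ changes $D$ by an affine morphism, and an open cover of $X$ gives an open cover of $D$.

The identity of $X$ defines a morphism $X\times\Aone\to D$, equivariant for the scaling action of $\Gm$ on $t$. Over $\{t\neq0\}$ it is $X\times\Gm\to Y\times\Gm$. Over $t=0$ it is the zero section of $D_0=\Tot(\TT_{X/Y}[1])$, on which $\Gm$ acts by scaling. By the definition of $D$, its tangent complex relative to $Y\times\Aone$ pulls back to $\TT_{X/Y}\otimes\CC[t]/(t)$. Therefore
\begin{equation}\label{eq-cot}
\LL_{X\times\Aone/D}\cong\LL_{X/Y}\otimes t^{-1}\CC[t]\,,
\end{equation}
and the natural map from $\LL_{X/Y}\otimes\CC[t]$ is the inclusion.

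\begin{lemma}\label{lem-form}
There is a $\Gm$-homogeneous relative closed $2$-form $\omega_D$ on $X\times\Aone\to D$ such that $t^2\omega_D$ is the pull-back of the form $\omega$ of $X$. It is non-degenerate and oriented.
\end{lemma}
\begin{proof}
We use the graded enhancement of de Rham complexes given by the $\Gm$-action, as in \cite[\S2.1.1]{Cal}, with $t$ of weight one. By \eqref{eq-cot}, the $p$-th Hodge graded piece of $\DR(X\times\Aone/D)$ is $\Gamma(X,\wedge^p\LL_{X/Y})[-p]\otimes t^{-p}\CC[t]$. So the two maps
$$
F^2\DR(X/Y)\longrightarrow\big(F^2\DR(X\times\Aone/D)\big)_{\text{weight }0}\overset{t^2}{\longleftarrow}\big(F^2\DR(X\times\Aone/D)\big)_{\text{weight }-2}
$$
are equivalences on graded pieces. The filtrations are complete, so they are equivalences, and this defines $\omega_D$. Under \eqref{eq-cot} its underlying $2$-form is that of $\omega$, which gives the non-degeneracy and the orientation.
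\end{proof}

\subsubsection{A resolution of the deformation space gives a projective family}

Let $D^\circ\subset D^{\cl}$ be the closure of $Y\times\Gm$, with its reduced structure. Resolution of singularities and principalization commute with smooth morphisms \cite[Chapter 3]{Kol}, so they apply to the stack $[D^\circ/\Gm]$ and to the ideal $(t)$. We get a $\Gm$-equivariant projective morphism $R\to D^\circ$, which is an isomorphism over $\{t\neq0\}$, such that $R$ is smooth and $R_0=\{t=0\}$ is a sum of smooth divisors with multiplicities.

Let $Z:=R\times_D(X\times\Aone)$, with the relative form $\omega_Z$ pulled back from $\omega_D$. The class of $t^2\omega_Z$ in $H^0\DR(Z/R)$ is the image of the class of $\omega$, which is zero. By Lemma \ref{lem-classical}, the class of $\omega_Z$ is zero too. So $Z$ is a symplectic fibration over $R$, and we set
$$
\mathcal X:=(R\to Y\times\Aone)_*Z\,.
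$$
The morphism $Z\to X\times\Aone$ is projective, being a base change of $R\to D$. The morphism $R\to Y\times\Aone$ is quasi-smooth, since its source and target are smooth. So $\mathcal X\to Z$ is a closed immersion by Remark \ref{rem-closed}. Hence $\mathcal X$ is a derived scheme with truncation projective over $S\times\Aone$. It is a deformation, with fibers
$$
\mathcal X_1=X\qquad\text{and}\qquad\mathcal X_0=(R_0\to Y)_*Z_0\,,
$$
where $Z_0$ is the restriction of $Z$ to $R_0$.

\subsubsection{The special fiber is a Darboux model}

Let $\EE$ be the restriction of $\TT_{X/Y}[1]$ to $X^{\cl}$. It has Tor-amplitude $[-1,1]$ and carries a non-degenerate symmetric form. As $X^{\cl}$ is quasi-projective, $\EE$ and its form are represented by a self-dual complex of vector bundles
$$
B\overset{\alpha}{\longrightarrow}E\overset{\alpha^\vee}{\longrightarrow}B^\vee\,,
$$
with $E$ orthogonal (\cite[\S4]{OT}, \cite[\S1]{Park0}). The orientation of $X$ orients $E$.

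Let $\tau$ be the fiber coordinate of $\Tot(E)$, and let $\mathbf K$ be the zero locus of $\alpha^\vee\tau$. Its algebra has one more generator $\eta$, which is $B^\vee$-valued of degree $-1$, with $\delta\eta=\alpha^\vee\tau$. Then $\Tot(\EE)=[\mathbf K/B]$, where $B$ translates $\tau$ through $\alpha$ and fixes $\eta$. Since $R_0$ is classical, $R_0\to D_0$ factors through $\Tot(\EE)$, and we put
$$
C:=R_0\times_{[\mathbf K/B]}\mathbf K\,.
$$
This is a $B$-torsor over $R_0$, so it is classical and quasi-smooth. The map $\tau:C\to\Tot(E)$ is projective and $\Gm$-equivariant. In particular $C$ is a scheme.

\begin{lemma}\label{lem-special}
We have $\tau\cdot\tau=0$ on $C$, and $Z_0\cong(C\to R_0)_*Z(E,\tau)$ as symplectic fibrations over $R_0$.
\end{lemma}
\begin{corollary}\label{cor-special}
$X$ is deformation equivalent to $\langle C,E,\tau\rangle$.
\end{corollary}
\begin{proof}[Proof of the Corollary]
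Push-forwards compose, so $\mathcal X_0\cong\langle C,E,\tau\rangle$.
\end{proof}

\begin{proof}[Proof of the Lemma]
The fibration $Z_0\to R_0$ is a base change of the zero section $X^{\cl}\to\Tot(\EE)$, and we first compute the restriction of $\omega_D$ to the latter. The $p$-th Hodge graded piece of $\DR(X^{\cl}/\Tot(\EE))$ is $\Gamma(\mathrm{Sym}^p\EE^\vee)$, which is homogeneous of degree $p$ in the fibers. So a closed $2$-form that is homogeneous of degree two is determined by its underlying $2$-form, and it suffices to exhibit one.

A model for the zero section is $\Spec\,\cO_{\mathbf K}[\xi,\pi]\to[\mathbf K/B]$. Here $\xi$ is $E$-valued of degree $-1$, $\pi$ is $B^\vee$-valued of degree $-2$, and
$$
\delta\xi=\tau\,,\qquad\delta\pi=\alpha^\vee\xi-\eta\,.
$$
Let $\theta$ be the $B$-valued relative Maurer--Cartan form of the torsor $\mathbf K\to[\mathbf K/B]$. Then $d\tau=\alpha\theta$, $d\eta=0$ and $d\theta=\delta\theta=0$. Put
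$$
f:=\tau\cdot\xi\,,\qquad\lambda:=\xi\cdot d\xi-2\,\pi\cdot\theta\,.
$$
We have $\delta(\xi\cdot d\xi)=\tau\cdot d\xi+\xi\cdot d\tau$ and $df=\tau\cdot d\xi-\xi\cdot d\tau$. Therefore
\begin{equation}\label{eq-moment}
\delta(\xi\cdot d\xi)-df=2\,(\alpha^\vee\xi)\cdot\theta\,,\qquad\delta\lambda-df=2\,\eta\cdot\theta\,.
\end{equation}
It follows that $d\lambda=d\xi\cdot d\xi-2\,d\pi\cdot\theta$ is killed by $\delta$ and by $d$. It is homogeneous of degree two, and its underlying $2$-form is the pairing of the self-dual complex. So it is the restriction of $\omega_D$.

We now pull back to $R_0$. As $C$ is classical, $\eta$ becomes zero. Thus $Z_0=\Spec\,\cO_C[\xi,\pi]$ with $\delta\pi=\alpha^\vee\xi$, and
$$
(\delta+d)(\lambda-f)=d\lambda-\tau\cdot\tau\,.
$$
We know that the form of $Z_0$ is exact, so $\tau\cdot\tau$ vanishes in $H^0\DR(Z_0/C)$. By Lemma \ref{lem-classical} it vanishes on the formal completion of $C$ along $\{\tau=0\}$. The image of its support under the proper map $C\to\Tot(E)$ is then closed, conical, and disjoint from the zero section. So the support is empty, and $\tau\cdot\tau=0$.

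Finally, the first identity of \eqref{eq-moment} says that the moment map of the pair \eqref{eq-darboux} along $C\to R_0$ is $-2\alpha^\vee\xi$. Passing to its zero locus amounts to adjoining $\pi$ with $\delta\pi=\alpha^\vee\xi$, and the resulting null-homotopy of $df$ is $\lambda$. This is the fibration $Z_0$.
\end{proof}

\subsection{Simplifying the Darboux model}

\subsubsection{The base can be made projective and smooth}

\begin{proof}[Proof of the first part of Theorem \ref{thm-main}]
Let $s$ be a coordinate on $\Aone$ with the same weight as $\tau$, and put
$$
W:=\big((C\times\Aone)\setminus\{\tau=0,\,s=0\}\big)/\Gm\,.
$$
This scheme is projective over $\PP(E\oplus\cO)$, hence over $S$, and it is smooth over $[R_0/\Gm]$. It contains $C$ as the complement of the Cartier divisor $\Delta=\{s=0\}$. The section $\tau$ extends to an isotropic section of $E(\Delta)$ with no zero on $\Delta$.

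Near $\Delta$ we thus have an isotropic line subbundle $\ell:=\cO(-\Delta)\,\tau\subset E$. We modify $E$ along $\Delta$ by setting
$$
E':=\ell(\Delta)+\ell^\perp+E(-\Delta)\ \subset\ E(\Delta)\,.
$$
Locally $E=\ell\oplus E_1\oplus\ell^\vee$, with $\ell\oplus\ell^\vee$ hyperbolic and orthogonal to $E_1$, and then $E'=\ell(\Delta)\oplus E_1\oplus\ell^\vee(-\Delta)$. So $E'$ is an oriented orthogonal bundle on $W$ which equals $E$ on $C$, and $\tau$ is an isotropic section of $E'$ with no zero on $\Delta$. Hence $\langle C,E,\tau\rangle=\langle W,E',\tau\rangle$.

Since $W$ is projective over $S$, scaling $\tau$ to zero is a deformation. With Corollary \ref{cor-special} we get $[X]=\Theta_{E'}[W]$.

Apply Corollary \ref{cor-add}\,\textbf{c)} to the divisor $[R_0/\Gm]\subset[R/\Gm]$, and pull back along the smooth morphism $W\to[R_0/\Gm]$. This gives $[W]=\sum\pm[P_j^{L_j}]$ in $\cQ(W)$, where the $P_j$ are smooth schemes projective over $W$. By Lemma \ref{lem-hyperbolic},
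$$
[X]=\sum\pm\,\langle P_j,E'\oplus L_j\oplus L_j^{-1}\rangle\,.
$$
By Corollary \ref{cor-group}, the signs can be absorbed in the orientations.
\end{proof}

\subsubsection{The orthogonal bundle can be removed after inverting $2$}

\begin{proof}[End of the proof of Theorem \ref{thm-main}]
Let $G\subset\cN(S/Y)\half$ be the image of $\Omega_*(S)\half$ under $\Theta$. It is an $\Omega_*(pt)$-submodule. By Corollary \ref{cor-group}, the second part of the Theorem says that $G$ is everything. By the first part, it suffices to show that $\langle P,E\rangle\in G$ for $P$ smooth and connected. We use induction on $\dim P$.

If $E$ has odd rank then $-\mathrm{id}_E$ reverses its orientation, so $2\langle P,E\rangle=0$. Assume that the rank is $2r$. Over the function field of $P$, the form becomes hyperbolic after a tower of quadratic extensions. So the bundle of full isotropic flags in $E$ has a rational multisection whose degree is a power of $2$, say $2^m$. Let $P'$ be a resolution of its closure.

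On $P'$ the bundle $E$ has a full isotropic flag. So it deforms over $\Aone$, as an oriented orthogonal bundle, to its associated graded $\bigoplus_{i=1}^r(L_i\oplus L_i^{-1})$. By Lemma \ref{lem-hyperbolic},
$$
\langle P',E\rangle=\pm\,\Theta\big(e(L_1)\cdots e(L_r)[P']\big)\,,
$$
and this lies in $G$ by Corollary \ref{cor-add}\,\textbf{b)}, applied on $P'$. On the other hand, applying $\Theta_E$ to the degree formula in $\Omega_*(P)$ gives
$$
\langle P',E\rangle=2^m\langle P,E\rangle+\sum c_i\,\langle P_i,E\rangle\,,\qquad\dim P_i<\dim P\,.
$$
The terms of the sum lie in $G$ by induction. So $\langle P,E\rangle\in G$.
\end{proof}

\section{Shifted cotangent bundles and oriented cobordism}

From now on $Y=pt$, so the exactness of $X$ is automatic. It remains a condition on families.

\subsection{Virtual Pontryagin classes are complete invariants}

Let $X$ have virtual dimension $n$. The Oh--Thomas class $[X]^{\vir}$ lies in $CH_{n/2}(X^{\cl})\half$, and is zero for odd $n$ \cite{OT}. For $X=\bfT^*[-2]M$ with $M$ smooth it is $[M]$. For a symplectic fibration over $\Aone$, the classes of the fibers are the Gysin pull-backs of a single class on the total space \cite{Park}; this is where exactness is used. Put $p_i(X):=(-1)^ic_{2i}(\TT_X)$. Then, for every monomial $p_I$ in the $p_i$, the push-forward of
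$$
p_I(X)\cap[X]^{\vir}
$$
to $CH_*(S)\half$ depends only on the class of $X$ in $\cN(S)$. We call these the \textit{virtual Pontryagin classes} of $X$ over $S$, and the \textit{virtual Pontryagin numbers} when $S=pt$. For $X=\bfT^*[-2]M$, the $K$-theory class of $\TT_X|_M$ is $T_M+T_M^\vee$. So the $p_i(X)$ are the usual Pontryagin classes of $M$.

\begin{theorem}\label{thm-thom}
\begin{enumerate}
\item There is an isomorphism of graded rings
$$
\Omega^{SO}_*\half\overset{\sim}{\longrightarrow}\cN(pt)\half
$$
which sends a smooth projective variety $M$ to $\bfT^*[-2]M$ and preserves Pontryagin numbers.
\item An element of $\cN(S)$ of a given virtual dimension is torsion if and only if its virtual Pontryagin classes vanish in $CH_*(S)\otimes\QQ$.
\end{enumerate}
\end{theorem}

Since $\cN(pt)$ is a group and $\Omega^{SO}_*\half$ is detected by Pontryagin numbers, we get the following.

\begin{corollary}
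Two oriented projective $(-2)$-shifted symplectic derived schemes $X$ and $X'$ of the same virtual dimension have the same virtual Pontryagin numbers if and only if, for some $k$, the disjoint unions of $2^k$ copies of $X$ and of $X'$ are deformation equivalent. In virtual dimension zero, $2^k$ copies of $X$ are deformation equivalent to $2^k|\deg[X]^{\vir}|$ reduced points, all with the same orientation, for large $k$. \hfill$\Box$
\end{corollary}

We recall the topological input (see \cite{Sto}, and \cite{LM} for $\Omega_*(pt)\cong MU_{2*}$). The ring $\Omega_*(pt)\half$ is polynomial over $\ZZ\half$, with one generator in each positive complex dimension. Let $s_j$ be the characteristic number given by the $j$-th power sum of the Chern roots. In odd dimension $j$, any class with $s_j=\pm2$ can serve as the generator. The forgetful map identifies the quotient by the odd-dimensional generators with $\Omega^{SO}_*\half$.

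\begin{proof}[Proof of the Theorem]
By Theorem \ref{thm-main}, the ring homomorphism $\Theta:\Omega_*(pt)\half\to\cN(pt)\half$ is surjective. For odd $j$ consider
$$
y_j:=\big[(\PP^{j+1})^{\cO(1)}\big]+\big[(\PP^{j+1})^{\cO(-1)}\big]\in\cQ(pt)\,.
$$
We have $\Theta(y_j)=0$ by Lemma \ref{lem-hyperbolic} and Corollary \ref{cor-group}. By Corollary \ref{cor-add}\,\textbf{b)}, $y_j$ is the image of some $x_j\in\Omega_j(pt)$. Virtual Chern numbers of projective quasi-smooth schemes are deformation invariant \cite{BF}, so we may compute $s_j(x_j)$ on $y_j$. The number $s_j$ of $(\PP^{j+1})^{\cO(m)}$ is $m(j+2-m^j)$. Hence
$$
s_j(x_j)=(j+1)-(j+3)=-2\,.
$$
So the $x_j$ can be taken as the odd-dimensional generators, and $\Theta$ induces a surjection $\Omega^{SO}_*\half\to\cN(pt)\half$. It preserves Pontryagin numbers, so it is injective. This proves the first part.

For the second part, a torsion element clearly has vanishing rational classes. Conversely, choose subvarieties of $S$ whose classes form a basis of $CH_*(S)\otimes\QQ$, and let $M_i$ be resolutions of them. We have $\Omega_*(S)\otimes_{\Omega_*(pt)}\ZZ\cong CH_*(S)$ by \cite[Theorem 4.5.1]{LM}. So the $[M_i]$ generate $\Omega_*(S)\otimes\QQ$ over $\Omega_*(pt)\otimes\QQ$. By Theorem \ref{thm-main} and the first part, an element of $\cN(S)\otimes\QQ$ of virtual dimension $n$ is a finite sum
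$$
\sum c_i\,\Theta[M_i]\,,\qquad c_i\in\Omega^{SO}_{n-2\dim M_i}\otimes\QQ\,.
$$
Suppose that some $c_i$ is non-zero, and let $r$ be the largest dimension of an $M_i$ with $c_i\neq0$. The virtual Pontryagin classes that lie in $CH_r(S)\otimes\QQ$ are the sums $\sum_{\dim M_i=r}p_I(c_i)\,[M_i]$, where $p_I(c_i)$ is a Pontryagin number. At least one of these sums is non-zero.
\end{proof}

\begin{example}
Let $X$ be a projective derived moduli scheme of stable sheaves on a Calabi--Yau fourfold, with its $(-2)$-shifted symplectic structure (\cite{PTVV}; see \cite{PY} for the rigidification), and assume that it is oriented. Take $S=X^{\cl}$ in Theorem \ref{thm-main}. We obtain a smooth projective scheme $M$, with a sign on each component, and a morphism $g:M\to X^{\cl}$ such that
$$
2^k\,p_I(X)\cap[X]^{\vir}=g_*\big(p_I(M)\cap[M]\big)\qquad\text{for all }I\,.
$$
The same $M$ computes any other additive deformation invariant over $S$ with values in a $\ZZ\half$-module. In particular, such an invariant is determined by its values on shifted cotangent bundles of smooth projective varieties.
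\end{example}

\subsection{Other shifts, and the prime $2$}

\begin{remark}
For shifts $n\leq-3$ the analogous classification is trivial. Over the cross $\{tt'=0\}$ let $Z=\Spec\,\cO[\xi,\eta]$, with $\xi,\eta$ of degrees $-1,-2$, $\delta\xi=t'$ and $\delta\eta=t\xi$. Its fiber at $(1,0)$ is a point and its fiber at $(0,1)$ is empty. For $n\leq-3$ its relative $n$-shifted cotangent bundle has the same truncation as $Z$, so it is projective over the cross. Taking products, every projective $n$-shifted symplectic derived scheme is deformation equivalent to the empty one.

For $n=-1$ our method fails, because the $(-1)$-shifted cotangent bundle of a projective quasi-smooth scheme is not projective unless the scheme is smooth.
\end{remark}

The prime $2$ was inverted for the first time at the end of Section \ref{sec-main}, in order to remove the orthogonal bundle. We do not know the $2$-primary structure of $\cN(pt)$. For instance, we do not know whether a single copy of an $X$ of virtual dimension zero can always be deformed to reduced points.

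Theorems \ref{thm-main} and \ref{thm-thom} show that the map below is surjective with torsion kernel, and bijective for $S=pt$. We have not proved that it is injective in general.

\begin{Conj}
For every quasi-projective $S$, shifted cotangent bundles induce an isomorphism
$$
\Omega_*(S)\otimes_{\Omega_*(pt)}\Omega^{SO}_*\half\overset{\sim}{\longrightarrow}\cN(S)\half\,.
$$
\end{Conj}

\end{document}
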